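\documentclass[runningheads]{llncs}
\usepackage{amssymb,amsmath}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title{Polylogarithmic inapproximability of\\ minimum representations of key Horn functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Polylogarithmic inapproximability for key Horn functions}
\institute{}
\maketitle

\begin{abstract}
A pure Horn function is key Horn if each of its bodies implies every variable. B\'erczi, Boros, \v{C}epek, Ku\v{c}era and Makino showed that the minimum number of clauses or literals representing such a function can be approximated within a factor $O(\log k)$, where $k$ is the size of a largest body. It remained open whether a constant factor is possible. We prove that a power of $\log k$ is unavoidable. Every constant factor is NP-hard, and for every $\gamma<1/13$ there is no polynomial time $O((\log k)^{\gamma})$-approximation unless NP has quasi-polynomial time algorithms. The proof connects key Horn minimization to the directed feedback vertex set problem.
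\end{abstract}

\section{Introduction}\label{sec:intro}

A pure Horn CNF is a conjunction of implications $B\to v$, where the body $B$ is a set of Boolean variables and the head $v$ is a single variable. The same object is studied as a directed hypergraph, as a set of functional dependencies, and as a basis of a closure system. Many CNFs describe the same function, and the Horn minimization problem asks for a shortest one. Six notions of length are in use \cite{ADS86,BBCKM}: the number of bodies (B), the body area (BA), the total area (TA), the number of clauses (C), the number of bodies plus clauses (BC), and the number of literals (L). We use these abbreviations for the minimization problems too.

Problem (B) is polynomially solvable \cite{ADS86,GD86,Maier80} and the other five are NP-hard. For functions of $n$ variables, (C) and (L) are hard to approximate even within $2^{\log^{1-o(1)}n}$ \cite{BDMT10,BG14}. On the positive side, (C) has a $(\frac14+\delta)n$-approximation for every $\delta>0$ \cite{BCM26}, and (L) has an $\binom n2$-approximation \cite{HK93}.

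Much better ratios are possible for \emph{key Horn functions}, in which every body implies all variables. Those with bodies of size two are the hydra functions of Sloan, Stasi and Tur\'an \cite{SST17}, for which Ku\v{c}era \cite{K17} proved that (C) is NP-hard. B\'erczi, Boros, \v{C}epek, Ku\v{c}era and Makino \cite{BBCKM} introduced the general class. They solved (BA) exactly, approximated (TA) within $2$, and approximated (C), (BC) and (L) within $O(\log k)$, where $k$ is the size of a largest body. Their logarithm comes from merging groups of bodies in $O(\log k)$ rounds and bounding the cost of each round by the optimum. One may hope that a better algorithm would avoid paying for every round. We know of no published lower bound for these three problems beyond NP-hardness.

In this paper we show that a polylogarithmic loss is necessary. Our main result is that for key Horn functions none of (C), (BC) and (L) can be approximated within $O((\log n)^\gamma)$ for any $\gamma<1/13$, unless NP has quasi-polynomial time algorithms. Under this assumption the best possible ratio is therefore $(\log k)^{\Theta(1)}$. The same reduction shows that every constant factor is NP-hard. Table~\ref{tab:results} compares these bounds with the earlier ones.

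\begin{table}[htbp]
\centering
\caption{Approximability of key Horn minimization. Bold entries are proved in this paper. They hold for every $\varepsilon>0$, unless NP has quasi-polynomial time algorithms.}
\label{tab:results}
\renewcommand{\arraystretch}{1.35}
\setlength{\tabcolsep}{6pt}
\begin{tabular}{|c|c|c|c|}
\hline
Measure & Exact problem & Inapproximability & Approximation \cite{BBCKM}\\
\hline
(B), (BA) & P \cite{BBCKM,Maier80} & -- & $1$\\
(TA) & NP-hard \cite{K17} & -- & $2$\\
(C), (BC) & NP-hard \cite{K17} & $\boldsymbol{(\log k)^{1/13-\varepsilon}}$ & $\lceil\log k\rceil+2$\\
(L) & NP-hard \cite{K17} & $\boldsymbol{(\log k)^{1/13-\varepsilon}}$ & $\frac{108}{17}\lceil\log k\rceil+2$\\
\hline
\end{tabular}
\end{table}

The proof has two parts. For a digraph $D$, let $\tau(D)$ be the smallest fraction of its vertices whose deletion leaves it acyclic. In the first part we arrange copies of $D$ in a tree of height $t$ and obtain a key Horn function whose optimum is proportional to $1+t\tau(D)$. The clauses at the leaves can be reused on every level of the tree, but to get access to them, each level has to pay for a feedback vertex set. The accumulation of a gap along a tree is in the spirit of the work of Halperin and Krauthgamer on group Steiner trees \cite{HK03}.

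The second part shows that it is hard to tell whether $\tau(D)$ is tiny or at least a constant. Under the Unique Games Conjecture, constant factor hardness of feedback sets is due to Guruswami, Manokaran and Raghavendra \cite{GMR08}, and gaps of the form we need are due to Svensson \cite{S13} and Guruswami and Lee \cite{GL16}. Recent preprints of OpenAI prove the conjecture \cite{OUG} and give a direct NP-hardness proof for every constant factor \cite{OFVS}. These results concern constant gaps, while we need a gap that is a power of the logarithm of the size of $D$.

We obtain such a gap by adapting OpenAI's reduction for vertex cover \cite{OVC}. From that work we take the placement of a Label Cover constraint on each pair of positions, a distance defined by compatible labels, and the decoding of labels from gradients of a Lipschitz function. We add three ingredients. Positions may be absent, which shortens the decoding. Tables indexed by all labels are replaced by short vectors, which saves an exponential in the size. Finally, directed cycles are created by a rotation of the complex plane, which plays the role of the cyclic shifts in \cite{GL16,S13}.

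The paper is organized as follows. Section~\ref{sec:prelim} collects definitions and known tools. Section~\ref{sec:tree} relates minimum representations to feedback vertex sets, and Section~\ref{sec:fvs} proves the gap for feedback vertex sets. The two parts are combined in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

Let $V$ be a set of $n$ variables. A \emph{pure Horn clause} is an implication $B\to v$ with $\emptyset\neq B\subseteq V$ and $v\in V\setminus B$. We abbreviate $\bigwedge_{v\in H}B\to v$ by $B\to H$. Given a pure Horn CNF $\Phi$ and a set $S\subseteq V$, \emph{forward chaining} starts from $S$ and keeps adding the head of a clause whose body lies in the current set. The final set $F_\Phi(S)$ does not depend on the order of the steps and is called the \emph{closure} of $S$.

A family $\cB$ of non-empty proper subsets of $V$ defines the \emph{key Horn function} $h_\cB=\bigwedge_{B\in\cB}B\to(V\setminus B)$. All our families are \emph{Sperner}, meaning that no member contains another. A pure Horn CNF $\Phi$ whose bodies belong to $\cB$ represents $h_\cB$ if and only if $F_\Phi(B)=V$ for every $B\in\cB$.

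For $\Phi=\bigwedge_i B_i\to H_i$ with distinct bodies $B_i$ and non-empty sets $H_i$, we consider the following measures:
\begin{itemize}
\item \textbf{(C)} $|\Phi|_C=\sum_i|H_i|$,
\item \textbf{(BC)} $|\Phi|_{BC}=\sum_i(|H_i|+1)$,
\item \textbf{(L)} $|\Phi|_L=\sum_i(|B_i|+1)|H_i|$.
\end{itemize}
The minimum of $|\Phi|_*$ over the representations of $h_\cB$ is denoted by $OPT_*(\cB)$.

\begin{lemma}[B\'erczi et al.~\cite{BBCKM}]\label{lem:bodies}
If $\cB$ is Sperner, then for each of these measures $h_\cB$ has a minimum representation whose set of bodies is $\cB$.
\end{lemma}

Digraphs have no loops, but may have opposite arcs. A \emph{feedback vertex set} of $D$ is a set $F$ of vertices such that $D-F$ is acyclic. Thus $\tau(D)$ is the minimum size of such a set divided by the number of vertices. We write $[s]=\{1,\dots,s\}$.

A \emph{Label Cover} instance consists of disjoint sets $U$ and $W$ of unknowns, an alphabet $\Sigma$, and a list of $M$ constraints. A constraint has a left end in $U$, a right end in $W$, and a set of allowed pairs in $\Sigma\times\Sigma$. The \emph{value} of the instance is the largest fraction of the constraints satisfied by an assignment $U\cup W\to\Sigma$. The PCP theorem and the parallel repetition theorem give the following.

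\begin{theorem}[\cite{ALMSS98,AS98,Raz98}]\label{thm:lc}
Given a 3-CNF $\psi$ and an integer $r\geq1$, one can construct in time $|\psi|^{O(r)}$ a Label Cover instance with $|\Sigma|\leq2^{O(r)}$ whose value is $1$ if $\psi$ is satisfiable and at most $2^{-r}$ otherwise.
\end{theorem}

We also use three standard facts from probability.

\smallskip\noindent\emph{Efron--Stein decomposition} \cite[Chapter 8]{OD14}. Let $f$ be a square integrable function of independent random variables $z_1,\dots,z_K$, and let $E_i$ denote averaging over $z_i$. Then $f$ is the orthogonal sum of the functions $f_S=\prod_{i\in S}(\mathrm{Id}-E_i)\prod_{i\notin S}E_i\,f$ for $S\subseteq[K]$. With $T_\theta=\prod_i(\theta\,\mathrm{Id}+(1-\theta)E_i)$ we have
\begin{equation}\label{eq:es}
T_\theta f=\sum_S\theta^{|S|}f_S\qquad\text{and}\qquad\sum_S|S|\,\|f_S\|_2^2=\sum_i\|f-E_if\|_2^2.
\end{equation}

\noindent\emph{Poincar\'e inequality.} Let $\DD$ be the closed unit disc in $\CC=\mathbb R^2$ with the uniform distribution. Every real Lipschitz function $f$ on a finite power of $\DD$ satisfies $\Var f\leq\EE\|\nabla f\|^2$. For one disc this holds with the constant $4/\pi^2<1$ \cite{PW60}, and the inequality passes to products with the same constant.

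\smallskip\noindent\emph{Paley--Zygmund inequality.} A bounded random variable $\xi\geq0$ with positive mean satisfies $\Pr[\xi\geq\EE\xi/2]\geq(\EE\xi)^2/(4\,\EE\xi^2)$.

\section{Minimum representations and feedback vertex sets}\label{sec:tree}

Throughout this section $D$ is a digraph on $[s]$ with $s\geq2$, and $t\geq2$ is an integer. Put $\tau=\tau(D)$, $b=st$ and $N=b^{t+1}$.

Take a complete $b$-ary tree with its leaves on level $0$ and its root on level $t$. The subtree rooted at a node $p$ is denoted by $T(p)$. The children of an inner node $p$ are named $p_{u,i}$, where $u\in[s]$ and $i\in[t]$. The second index is read modulo $t$, so each vertex of $D$ corresponds to a ring of $t$ children.

The nodes \emph{own} pairwise disjoint sets of variables:
\begin{itemize}
\item a leaf $p$ owns a set $X_p$ of size $b$;
\item a node $p$ on level $j\geq0$ owns a set $J_p$ of size $b^j$;
\item a node $p$ on level $j\geq1$ owns, for each $u\in[s]$, a set $Y_{p,u}$ of size $b^j$.
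\end{itemize}
These sets contain $N+(t+1)b^t+tsb^t\leq3N$ variables. The ground set $V$ consists of them and of a set $Z$ of $3N$ further variables, whose only purpose is to make the bodies similar in size. For an inner node $p$ we put
\[
X_{p,u}=\bigcup_{i\in[t]}X_{p_{u,i}}\qquad\text{and}\qquad X_p=\bigcup_{u\in[s]}X_{p,u}.
\]
Hence $|X_p|=b^{j+1}$ for every node on level $j$.

We define sets $S_p$ from the top down. The root gets the set $Z$, and
\begin{equation}\label{eq:base}
S_{p_{u,i}}=S_p\cup Y_{p,u}\cup X_{p_{u,i-1}}\cup\bigcup_{w:\,(w,u)\text{ is an arc of }D}X_{p,w}.
\end{equation}
The body of a node $p$ is $B_p=S_p\cup J_p$, and $\cB=\cB(D,t)$ is the family of all these bodies. It is Sperner, because $J_p$ meets no body other than $B_p$.

Since $D$ has no loops and $t\geq2$, the following holds.
\begin{quote}
$(\ast)$ The variables added in \eqref{eq:base} when passing from $p$ to a child $q$ have their owners in $T(p)\setminus T(q)$.
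\end{quote}
In particular, $B_p\cap X_p=\emptyset$ for every node $p$.

The intended use of the bodies is as follows. A node $p$ needs the set $X_p$ in order to reach the next node of its ring. It can collect $X_p$ from its own children, but their ring $u$ becomes available only when $X_{p,w}$ has been derived for every arc $(w,u)$.

\begin{lemma}\label{lem:upper}
The function $h_\cB$ has a representation with bodies in $\cB$ and with at most $(t\tau+5)N$ clauses.
\end{lemma}
\begin{proof}
Let $F$ be a feedback vertex set of size $\tau s$. For each leaf $p$ take $B_p\to X_p$, which gives $N$ clauses in total. For each node $p$ on a level $j\geq1$ take
\begin{itemize}
\item[(a)] $B_p\to X_{p,u}$ for all $u\in F$;
\item[(b)] $B_p\to Y_{p,u}\cup X_{p_{u,t}}$ for all $u\in[s]$, and $B_p\to J_q$ for all children $q$ of $p$;
\item[(c)] $B_{p_{u,i}}\to J_{p_{u,i+1}}$ for all $u\in[s]$ and $i<t$, and $B_{p_{u,t}}\to J_p$ for all $u\in[s]$.
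\end{itemize}
These are at most $\tau b^{j+1}+(3s+2)b^j\leq(\tau+4/t)b^{j+1}$ clauses. Level $j$ has $b^{t-j}$ nodes, so the total is at most $(t\tau+5)N$.

We claim that the closure $C$ of $B_p$ contains $X_p$ and the bodies of all nodes of $T(p)$. We use induction on the level, the claim being clear for leaves. Let $p$ be an inner node. By (a), $X_{p,u}\subseteq C$ for $u\in F$. Go through the other vertices in a topological order of $D-F$. When $u$ is reached, we already know that $X_{p,w}\subseteq C$ for every arc $(w,u)$. Together with (b) this gives $B_{p_{u,1}}\subseteq C$, and so $X_{p_{u,1}}\subseteq C$ by induction. Then $B_{p_{u,2}}\subseteq C$, and continuing around the ring we get $X_{p,u}\subseteq C$. Hence $X_p\subseteq C$. By (b), $C$ now contains the bodies of all children of $p$, and the claim follows by induction.

By the claim and (c), the closure of $B_{p_{u,i}}$ contains $B_{p_{u,i+1}}$ for $i<t$, and the closure of $B_{p_{u,t}}$ contains $B_p$. So the closure of every body contains the body of the root, whose closure is $V$ by the claim.\qed
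\end{proof}

For the lower bound we follow forward chaining until it reaches a body outside a given subfamily, as in \cite{BBCKM}. The difficulty is to show that different levels need different clauses.

Fix a representation $\Phi$ of $h_\cB$ with bodies in $\cB$. No head lies in $Z$, so every head has an owner. The \emph{apex} of a clause $B_q\to v$ is the lowest common ancestor of $q$ and the owner of $v$. Let $\Phi_p$ consist of the clauses $B_q\to v$ of $\Phi$ with $q\in T(p)$.

\begin{lemma}\label{lem:inside}
If $p$ is on level $j\geq1$ and $X_p\subseteq F_{\Phi_p}(B_p)$, then at least $\tau b^{j+1}$ clauses of $\Phi_p$ have apex $p$.
\end{lemma}
\begin{proof}
Let $F$ be the set of those $u\in[s]$ for which every variable of $X_{p,u}$ is the head of a clause of $\Phi_p$ with apex $p$. Since $|X_{p,u}|=b^{j+1}/s$, it is enough to show that $F$ is a feedback vertex set.

Run forward chaining for $\Phi_p$ from $B_p$, one variable at a time, and let $\theta_u$ be the first moment at which all of $X_{p,u}$ is present. Take $u\notin F$. As $B_p\cap X_p=\emptyset$, some $v\in X_{p,u}$ is added by a clause $B_q\to v$ whose apex is strictly below $p$. Then $q$ and the owner of $v$ lie in the same subtree $T(p_{u,i})$. By \eqref{eq:base}, $B_q$ contains $X_{p,w}$ for every arc $(w,u)$, and so $\theta_w<\theta_u$ for every such arc. Hence $D-F$ is acyclic.\qed
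\end{proof}

\begin{lemma}\label{lem:outside}
Let $p$ be a node other than the root, and suppose that $X_p\not\subseteq F_{\Phi_p}(B_p)$. Then $p$ has a proper ancestor $a$, say on level $j'$, such that at least $b^{j'}$ clauses of $\Phi_p$ have apex $a$.
\end{lemma}
\begin{proof}
The set $C=F_{\Phi_p}(B_p)$ contains a body $B_q$ with $q\notin T(p)$. Indeed, otherwise $C$ is closed under all of $\Phi$, so $C=V$, and $C$ contains the body of the root after all. Let $a$ be the lowest common ancestor of $p$ and $q$, let $j'$ be its level, and let $p\in T(a_{u,i})$. We choose a set $H\subseteq B_q\setminus B_p$ of size $b^{j'}$.

If $q=a$, take $H=J_a$. Otherwise $q\in T(a_{w,l})$ with $(w,l)\neq(u,i)$. If $w\neq u$, take $H=Y_{a,w}$. If $w=u$, take $H=X_{a_{u,l-1}}$, which lies in $B_q$ by \eqref{eq:base}. In this last case $l-1\neq i$ because $X_p\not\subseteq C$, and $l-1\neq i-1$ because $l\neq i$. So the step from $a$ to $a_{u,i}$ adds no variable of $H$. By $(\ast)$, neither does any other step on the path from the root to $p$. Thus $H\cap B_p=\emptyset$ in all cases.

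Since $H\subseteq C\setminus B_p$, each variable of $H$ is the head of a clause of $\Phi_p$. Its owner lies in $T(a)\setminus T(a_{u,i})$, so this clause has apex $a$.\qed
\end{proof}

\begin{lemma}\label{lem:lower}
$|\Phi|_C\geq(t-1)\tau N/3$.
\end{lemma}
\begin{proof}
Let a clause $B_q\to v$ with apex $a$ on level $j'$ pay the nodes on the path from $q$ to $a$. It pays $1$ to $a$, and $b^{j+1-j'}$ to the node of the path on level $j<j'$. Every clause pays at most $1+(1+1/b+1/b^2+\cdots)\leq3$ in total. By Lemmas~\ref{lem:inside} and~\ref{lem:outside}, a node on level $j$ with $1\leq j\leq t-1$ receives at least $\tau b^{j+1}$. Each of these $t-1$ levels therefore receives at least $\tau N$.\qed
\end{proof}

\begin{theorem}\label{thm:transfer}
The family $\cB(D,t)$ has at most $6N$ variables, where $N=(st)^{t+1}$, and it can be constructed in time polynomial in $N$. With $\sigma_C=\sigma_{BC}=N$ and $\sigma_L=3N^2$, we have
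\[
\frac{(t-1)\,\tau(D)}3\;\leq\;\frac{OPT_*(\cB(D,t))}{\sigma_*}\;\leq\;2\,t\,\tau(D)+10\qquad\text{for }*\in\{C,BC,L\}.
\]
\end{theorem}
\begin{proof}
Every body satisfies $3N\leq|B|+1\leq6N$. So a CNF $\Phi$ with bodies in $\cB$ satisfies $3N|\Phi|_C\leq|\Phi|_L\leq6N|\Phi|_C$, and also $|\Phi|_C\leq|\Phi|_{BC}\leq2|\Phi|_C$. Now apply Lemmas~\ref{lem:bodies}, \ref{lem:upper} and~\ref{lem:lower}.\qed
\end{proof}

\section{Hardness of estimating $\tau(D)$}\label{sec:fvs}

In this section we turn a 3-CNF $\psi$ into a digraph $D$ such that $\tau(D)$ is small exactly when $\psi$ is satisfiable. Let $K$ be an integer larger than a suitable absolute constant, and put $\lambda=K^{-1/2}$. Apply Theorem~\ref{thm:lc} with $r=\lceil2\log_2K\rceil$. The resulting instance has $|\Sigma|\leq K^{O(1)}$ and $M\leq|\psi|^{O(\log K)}$, and its value is at most $K^{-2}$ if $\psi$ is unsatisfiable.

\subsection{Configurations and their distance}

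We call the elements of $[K]$ \emph{positions}. A \emph{question} for position $i$ is a tuple $q_i=(q_{ij})_{j\neq i}$ of unknowns, with $q_{ij}\in U$ for $j>i$ and $q_{ij}\in W$ for $j<i$. A \emph{label} is an element of $\Lambda=\Sigma^{K-1}$. When a label $a$ is used at position $i$, its entries are written $a(j)$, $j\neq i$. Given questions at positions $i<j$, the labels $a_i$ and $a_j$ are \emph{compatible} if the pair $(a_i(j),a_j(i))$ is allowed by every constraint with ends $q_{ij}$ and $q_{ji}$.

Put $d=\lceil2K\ln(2|\Lambda|)\rceil=O(K^2\log K)$. We fix unit vectors $\varphi(a)\in\{\pm d^{-1/2}\}^d$ for $a\in\Lambda$ such that
\begin{equation}\label{eq:code}
|\varphi(a)\cdot\varphi(a')|\leq\lambda\qquad\text{whenever }a\neq a'.
\end{equation}
By Hoeffding's inequality, a random vector of this form violates \eqref{eq:code} against a fixed one with probability at most $2e^{-\lambda^2d/2}\leq1/|\Lambda|$. So the vectors can be found one after another by exhaustive search, in time $2^{O(d)}$. For $y\in\CC^d$ we write $y\cdot\varphi(a)=\sum_ry_r\varphi(a)_r$.

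In a \emph{configuration} $x$, each position $i$ is either \emph{absent}, or \emph{present} with a question $q_i$ and a vector $y_i\in\DD^d$. Two configurations \emph{match} at $i$ if $i$ is absent in both, or present in both with the same question. A \emph{selection} for $x$ and $x'$ is a set $I$ of present positions at which they match, together with pairwise compatible labels $a_i$, $i\in I$. Let $\Delta(x,x')$ be the number of positions at which they do not match, and define
\begin{equation}\label{eq:dist}
\rho(x,x')=2\Delta(x,x')+\max_{(I,a)}\ \sum_{i\in I}\min\bigl\{2,\,|(y_i-y_i')\cdot\varphi(a_i)|\bigr\},
\end{equation}
where the maximum is over all selections, including the empty one.

\begin{proposition}\label{prop:triangle}
The function $\rho$ satisfies the triangle inequality.
\end{proposition}
\begin{proof}
Let $(I,a)$ attain the maximum for $x$ and $x''$, and let $x'$ be a third configuration. Let $I'$ consist of the positions of $I$ at which $x'$ matches $x$. A position that is in $I\setminus I'$ or is counted by $\Delta(x,x'')$ contributes at most $2$ to $\rho(x,x'')$, and it is counted by $\Delta(x,x')$ or $\Delta(x',x'')$. The restriction of $a$ to $I'$ is a selection for both pairs $x,x'$ and $x',x''$, and on $I'$ the triangle inequality holds term by term.\qed
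\end{proof}

A \emph{seed} $c$ chooses a constraint $c_{ij}$ for every pair $i<j$ of positions. It determines the questions: $q_{ij}$ is the left end of $c_{ij}$ and $q_{ji}$ is its right end. A \emph{sample} is a pair $(c,z)$, where $c$ is a seed and $z_i=(\beta_i,y_i)\in\{0,1\}\times\DD^d$ for $i\in[K]$. In its configuration $x(c,z)$, position $i$ is absent if $\beta_i=0$, and is present with question $q_i$ and vector $y_i$ otherwise. In a random sample all $c_{ij}$, $\beta_i$ and $y_i$ are independent and uniform. Note that the configuration does not record the questions of the absent positions.

\subsection{Variance of Lipschitz functions}

Let $f$ be a real function on configurations with $|f(x)-f(x')|\leq\rho(x,x')$ for all $x,x'$. Such a function can have variance of order $K$ over the vectors $y_i$ when $\psi$ is satisfiable. We show that otherwise the variance is only $O(\sqrt K)$.

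Once the present positions and their questions are fixed, $f$ is a Lipschitz function of the vectors $y_i$. It is therefore differentiable almost everywhere, and we ignore the exceptional null sets. Let $\nabla_if\in\CC^d$ be its gradient in $y_i$ with respect to the real inner product $\langle g,\eta\rangle=\operatorname{Re}\sum_r\overline{g_r}\,\eta_r$. At an absent position we set $\nabla_if=0$. Taking directional derivatives in \eqref{eq:dist} gives
\begin{equation}\label{eq:grad}
\sum_i\langle\nabla_if(x),\eta_i\rangle\leq\max_{(I,a)}\ \sum_{i\in I}|\eta_i\cdot\varphi(a_i)|\qquad\text{for all }\eta_1,\dots,\eta_K\in\CC^d,
\end{equation}
where $(I,a)$ ranges over the selections for the pair $x,x$.

For $g\in\CC^d$ and $a\in\Lambda$ let $\alpha_g(a)=\max\{0,|g\cdot\varphi(a)|-\lambda\}$. The next proposition lets us use these numbers as probabilities.

\begin{proposition}\label{prop:list}
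If $g=\nabla_if(x)$, then $\sum_{a\in\Lambda}\alpha_g(a)\leq1$.
\end{proposition}
\begin{proof}
Let $L=\{a\mid\alpha_g(a)>0\}$ and $\eta=\sum_{a\in L}u_a\varphi(a)$, where $u_a=g\cdot\varphi(a)/|g\cdot\varphi(a)|$. Apply \eqref{eq:grad} with $\eta_i=\eta$ and zero vectors elsewhere. By \eqref{eq:code},
\[
\sum_{a\in L}|g\cdot\varphi(a)|=\langle g,\eta\rangle\leq\max_{a'\in\Lambda}|\eta\cdot\varphi(a')|\leq1+\lambda|L|,
\]
which is the statement.\qed
\end{proof}

Take a random sample $(c,z)$, and obtain $z'$ from $z$ by resampling each $z_i$ independently with probability $\lambda$. Let
\[
J=\{i\mid\beta_i=0,\ \beta_i'=1\}
\]
be the set of positions that have just become present, so $\Pr[i\in J]=\lambda/4$. For $i\in J$ let $x^i$ be the configuration of the sample obtained from $(c,z)$ by replacing only $z_i$ with $z_i'$. Put $g_i=\nabla_if(x^i)$ and $g_i'=\nabla_if(x(c,z'))$.

\begin{proposition}\label{prop:batch}
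If $\psi$ is unsatisfiable, then $\EE\sum_{i\in J}\langle g_i',g_i\rangle\leq9/4$.
\end{proposition}
\begin{proof}
Write $\alpha_i=\alpha_{g_i}$. For $i<j$ in $J$, let $P_{ij}$ be the sum of $\alpha_i(a)\alpha_j(a')$ over all compatible pairs of labels $a,a'$ at these positions. Let $P=\sum_{i<j\text{ in }J}P_{ij}$.

Apply \eqref{eq:grad} at $x(c,z')$ with $\eta_i=g_i$ for $i\in J$ and $\eta_i=0$ otherwise. For some selection $(I,a)$ we get
\[
\sum_{i\in J}\langle g_i',g_i\rangle\leq\lambda|J|+\mu,\qquad\text{where }\mu=\sum_{i\in I\cap J}\alpha_i(a_i).
\]
Each term of $\mu$ is at most $1$ and the labels are pairwise compatible, so $\mu^2\leq\mu+2P$. As $\mu-1\leq\mu(\mu-1)$, it follows that $\mu\leq1+2P$.

To bound $P$, fix $z$ and $z'$, two positions $i<j$ in $J$, and all constraints of the seed except $c_{ij}$. Position $j$ is absent in $x^i$. Hence $x^i$, and with it $\alpha_i$, depends on $c_{ij}$ only through its left end. In the same way, $\alpha_j$ depends only on the right end.

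This defines a random assignment for the Label Cover instance. For every left end $u$, draw a label $a$ according to the weights $\alpha_i$ that arise when $q_{ij}=u$, and give $u$ the symbol $a(j)$. The draw is possible by Proposition~\ref{prop:list}, with any leftover probability going to an arbitrary label. Treat the right ends independently in the same manner, using $\alpha_j$ and the entry $a(i)$. The expected fraction of satisfied constraints is at least the average of $P_{ij}$ over $c_{ij}$. So this average is at most $K^{-2}$.

Summing over the pairs gives $\EE P\leq1/2$. Since $\lambda\,\EE|J|=\lambda^2K/4=1/4$, the proposition follows.\qed
\end{proof}

\begin{lemma}\label{lem:variance}
If $\psi$ is unsatisfiable, then $\EE\,\Var\bigl(f(x(c,z))\mid c,\beta\bigr)\leq6\sqrt K$.
\end{lemma}
\begin{proof}
Fix $c$ and regard $f$ as a function of $z$. Changing one $z_i$ changes $f$ by at most $2$, so $\|f-E_if\|_2^2\leq1$. By \eqref{eq:es}, $\sum_S|S|\,\|f_S\|_2^2\leq K$.

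Let $\Pi f=f-\EE[f\mid\beta]$. We have to bound the average of $\|\Pi f\|_2^2$ over $c$. The operator $\Pi$ is an orthogonal projection and commutes with every $E_i$. Put $\theta=\sqrt{1-\lambda}$. Since $1\leq(1-\lambda)^{|S|}+\lambda|S|$,
\begin{equation}\label{eq:split}
\|\Pi f\|_2^2=\sum_S\|\Pi f_S\|_2^2\leq\|\Pi T_\theta f\|_2^2+\lambda K.
\end{equation}

Let $T_\theta^{(i)}$ be the operator $T_\theta$ with its $i$th factor omitted. As $E_if$ does not depend on $y_i$, we have $\nabla_iT_\theta f=\theta\,T_\theta^{(i)}\nabla_if$. The Poincar\'e inequality, applied for each $\beta$, gives
\[
\|\Pi T_\theta f\|_2^2\leq\sum_i\EE\bigl\|T_\theta^{(i)}\nabla_if\bigr\|^2=\sum_i\EE\bigl\langle\nabla_if,\,T^{(i)}_{1-\lambda}\nabla_if\bigr\rangle.
\]
The $i$th term on the right is the expected inner product of $\nabla_if$ at two points which share $z_i$ and whose other coordinates are related as in $z$ and $z'$. The product vanishes when $\beta_i=0$. Given $\beta_i=1$, the two points are distributed as $x^i$ and $x(c,z')$ given $i\in J$. The term therefore equals $\frac12\EE[\langle g_i',g_i\rangle\mid i\in J]$, and so
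\[
\|\Pi T_\theta f\|_2^2\leq\frac2\lambda\,\EE\Bigl[\sum_{i\in J}\langle g_i',g_i\rangle\Bigm|c\Bigr].
\]
Now average \eqref{eq:split} over $c$. By Proposition~\ref{prop:batch} the result is at most $9/(2\lambda)+\lambda K\leq6\sqrt K$.\qed
\end{proof}

\subsection{The digraph}

Set
\[
A=16K^{1/4},\qquad\nu=\lceil12\ln K\rceil,\qquad\kappa=\lfloor K/\nu\rfloor,\qquad R=\sqrt\kappa/30.
\]
Let $m$ be the largest multiple of $4$ with $m\leq R/(A+1)$. Then $m=\Theta(K^{1/4}/\sqrt{\log K})$, and $m\geq4$ because $K$ is large. Let $\omega$ be the complex number of modulus $1$ and argument $2\pi/m$. It acts on samples and configurations by multiplying every vector $y_i$. This action preserves $\rho$ and the distribution of a random sample.

Put $\ell=64K^2dm$. Cut $\DD$ into $\ell$ concentric rings of equal area and into $\ell$ equal sectors. This gives $\ell^2$ cells of equal area and of diameter at most $\ell^{-1/2}+2\pi/\ell\leq8/\sqrt\ell$. The \emph{centre} of a cell is its point of middle radius and middle argument. To \emph{round} a sample, replace each entry of each $y_i$ by the centre of its cell. Rounding moves the configuration by a distance of at most $8K\sqrt{d/\ell}\leq1$. It commutes with $\omega$, because $m$ divides $\ell$.

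The vertices of $D$ are the rounded samples, and we write $x(v)$ for the configuration of a vertex $v$. A random sample rounds to a uniformly random vertex. The action of $\omega$ splits the vertices into \emph{orbits} of size $m$. For distinct vertices $v$ and $v'$, compute $\rho(\omega x(v),x(v'))-A$ with error less than $1/2$, and include the arc $(v,v')$ if the result is at most $1/2$. Thus, for $v\neq v'$,
\begin{equation}\label{eq:arc}
\rho(\omega x(v),x(v'))\leq A\ \Longrightarrow\ (v,v')\text{ is an arc}\ \Longrightarrow\ \rho(\omega x(v),x(v'))\leq A+1.
\end{equation}

\begin{lemma}\label{lem:yes}
If $\psi$ is satisfiable, then $\tau(D)\leq1/K+(2\nu+2)/m$.
\end{lemma}
\begin{proof}
Fix an assignment satisfying all constraints. It gives each question $q$ a label $a(q)$, and these labels are always compatible. Choose disjoint sets $G_1,\dots,G_\nu$ of $\kappa$ positions each. Let $\clip(w)=w/\max\{1,|w|\}$ be the projection of $\CC$ onto $\DD$, and put
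\[
\zeta_l(x)=\sum_{i\in G_l\text{ present in }x}\clip\bigl(y_i\cdot\varphi(a(q_i))\bigr).
\]
We have $\zeta_l(\omega x)=\omega\zeta_l(x)$. Since $|\clip(w)-\clip(w')|\leq\min\{2,|w-w'|\}$, we also have $|\zeta_l(x)-\zeta_l(x')|\leq\rho(x,x')$.

We first show that some $|\zeta_l|$ is usually large. Take a random sample and condition on its seed. For independent, rotation invariant complex random variables $\xi_i$,
\begin{equation}\label{eq:fourth}
\EE\Bigl|\sum_i\xi_i\Bigr|^4=\sum_i\EE|\xi_i|^4+2\sum_{i\neq j}\EE|\xi_i|^2\,\EE|\xi_j|^2.
\end{equation}
The modulus of a uniform point of $\DD$ has second moment $1/2$ and fourth moment $1/3$. So $w=y_i\cdot\varphi(a(q_i))$ has $\EE|w|^2=1/2$ and $\EE|w|^4\leq1/2$, and the Paley--Zygmund inequality gives $\Pr[|w|^2\geq1/4]\geq1/8$. Hence $\zeta_l$ is a sum of $\kappa$ independent, rotation invariant terms $\beta_i\clip(w)$, each of modulus at most $1$ and of second moment at least $1/64$. Thus $e=\EE|\zeta_l|^2\geq\kappa/64\geq1$, and $\EE|\zeta_l|^4\leq e+2e^2\leq3e^2$ by \eqref{eq:fourth}.

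Using Paley--Zygmund again, $|\zeta_l|\geq\sqrt\kappa/12$ with probability at least $1/12$. These events are independent for different $l$, and $\sqrt\kappa/12-1>2R$ because $K$ is large. After rounding, the fraction of vertices with $|\zeta_l|\leq2R$ for all $l$ is therefore at most $(11/12)^\nu\leq1/K$.

Now choose $r\in[R,2R]$ and $\vartheta\in[0,2\pi)$ independently and uniformly. Call an index $l$ \emph{large} at $v$ if $|\zeta_l(x(v))|>r$. Delete $v$ if
\begin{itemize}
\item[(a)] no index is large at $v$, or
\item[(b)] $\bigl||\zeta_l(x(v))|-r\bigr|\leq A+1$ for some $l$, or
\item[(c)] for the first large index $l$, the argument of $\zeta_l(x(v))$ lies in $[\vartheta,\vartheta+4\pi/m)$ modulo $2\pi$.
\end{itemize}
The expected fractions of vertices deleted by these rules are at most $1/K$, $2\nu(A+1)/R\leq2\nu/m$, and $2/m$. It remains to show that no directed cycle survives.

Let $(v,v')$ be an arc between surviving vertices. By \eqref{eq:arc}, $|\zeta_l(x(v'))-\omega\zeta_l(x(v))|\leq A+1$ for all $l$. By (b), the same indices are large at $v$ and $v'$. For the first of them, the quotient $\zeta_l(x(v'))/(\omega\zeta_l(x(v)))$ is within $(A+1)/R\leq1/m$ of $1$. Its argument is thus at most $\arcsin(1/m)<2\pi/m$ in absolute value. So along the arc the argument of $\zeta_l$ advances by an amount strictly between $0$ and $4\pi/m$. Along a cycle it would make at least one full turn, and it would visit the interval in (c). This is a contradiction.\qed
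\end{proof}

\begin{lemma}\label{lem:no}
If $\psi$ is unsatisfiable, then $\tau(D)>1/8$.
\end{lemma}
\begin{proof}
Suppose that a feedback vertex set $F$ contains at most $1/8$ of the vertices, and let $\preceq$ be a topological order of $D-F$. Call an orbit \emph{good} if at most $m/4$ of its vertices are in $F$. At least half of the orbits are good. For $v\notin F$, let $\rank(v)$ be the number of vertices $w\notin F$ in its orbit with $w\preceq v$. Define
\begin{align*}
Q^+&=\{v\mid v\notin F,\ \rank(v)>m/2\},\\
Q^-&=\{v\mid\text{the orbit of $v$ is good},\ \omega v\notin F,\ \rank(\omega v)\leq m/4\}.
\end{align*}
Each of these sets contains at least $m/4$ vertices of every good orbit.

We claim that $\rho(x(v),x(v'))>A$ whenever $v\in Q^+$ and $v'\in Q^-$. Assume the opposite. By \eqref{eq:arc}, each of the pairs $(v,\omega v')$ and $(\omega^{j-1}v',\omega^jv)$, $j\in[m]$, is an arc or consists of two equal vertices. More than $m/2$ values of $j$ satisfy $\omega^jv\notin F$ and $\omega^jv\preceq v$. For more than $m/4$ of them also $\omega^{j-1}v'\notin F$, and then
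\[
\omega^{j-1}v'\preceq\omega^jv\preceq v\preceq\omega v'.
\]
So $\rank(\omega v')>m/4$. This contradiction proves the claim.

By Proposition~\ref{prop:triangle}, the function $f(x)=\min_{v\in Q^+}\rho(x,x(v))$ satisfies $|f(x)-f(x')|\leq\rho(x,x')$. Let $x$ be the configuration of a sample that rounds into a good orbit. Then $f(\omega^jx)\leq1$ for at least a quarter of the values $j\in[m]$, and by the claim $f(\omega^jx)\geq A-1$ for at least a quarter of them. So the variance of $f(\omega^jx)$ over a uniform $j$ is at least $(A-2)^2/16$.

Multiplication by $\omega$ preserves the distribution of a sample conditioned on $c$ and $\beta$. Hence the conditional variance of $f$ is at least the conditional expectation of its variance over $j$. We obtain
\[
\EE\,\Var\bigl(f(x(c,z))\mid c,\beta\bigr)\geq\frac{(A-2)^2}{32}\geq\frac{196}{32}\sqrt K>6\sqrt K,
\]
contrary to Lemma~\ref{lem:variance}.\qed
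\end{proof}

\begin{theorem}\label{thm:fvs}
There are constants $c_0$ and $K_0$ with the following property. Given a 3-CNF $\psi$ and an integer $K\geq K_0$, one can construct a digraph $D$ deterministically in time
\[
\exp\bigl(O(K^3\log^2K+K^2\log K\log|\psi|)\bigr)
\]
such that $\tau(D)\leq c_0K^{-1/4}\log^{3/2}K$ if $\psi$ is satisfiable, and $\tau(D)>1/8$ otherwise.
\end{theorem}
\begin{proof}
The bounds on $\tau(D)$ follow from Lemmas~\ref{lem:yes} and~\ref{lem:no}. The digraph has $M^{\binom K2}2^K\ell^{2Kd}$ vertices, where $d=O(K^2\log K)$ and $\ell=K^{O(1)}$. A distance \eqref{eq:dist} is computed to the required accuracy by trying the at most $(|\Lambda|+1)^K=\exp(O(K^2\log K))$ candidate selections.\qed
\end{proof}

\section{Inapproximability results for (C), (BC), and (L)}\label{sec:main}

We can now prove our main result.

\begin{theorem}\label{thm:main}
The following hold for each of the problems (C), (BC) and (L), restricted to key Horn functions.
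\begin{itemize}
\item[(i)] Approximation within any constant factor is NP-hard.
\item[(ii)] If there is a polynomial time $O((\log n)^\gamma)$-approximation algorithm for some $\gamma<1/13$, then every problem in NP can be solved in deterministic time $L^{O(\log^3L)}$ on inputs of length $L$.
\end{itemize}
As $k\leq n$, statement (ii) also holds with $\log k$ in place of $\log n$.
\end{theorem}
\begin{proof}
Given $\psi$ and a large $K$, construct $D$ by Theorem~\ref{thm:fvs}, and let $s$ be its number of vertices. Put
\[
t=\bigl\lfloor K^{1/4}/(c_0\log^{3/2}K)\bigr\rfloor\geq2
\]
and construct $\cB=\cB(D,t)$. By Theorem~\ref{thm:transfer}, $OPT_*(\cB)\leq12\sigma_*$ if $\psi$ is satisfiable, and $OPT_*(\cB)\geq(t-1)\sigma_*/24$ if it is not. An algorithm whose ratio on $\cB$ is less than $(t-1)/288$ therefore decides whether $\psi$ is satisfiable.

For a fixed $K$ both constructions take polynomial time, and $t$ tends to infinity with $K$. This proves (i).

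For (ii) we may assume that $|\psi|$ is large, and we take $K=\lceil\log|\psi|\rceil$. Then $\log s=O(K^3\log^2K)$, and so
\[
\log n=O(t\log(st))=O\bigl(K^{13/4}\sqrt{\log K}\bigr).
\]
If $\gamma<1/13$, then $(\log n)^\gamma=o(t)$, so the assumed algorithm decides satisfiability. The total running time is $\exp(O(K^4))=|\psi|^{O(\log^3|\psi|)}$.\qed
\end{proof}

The same proof shows that the ratio in (ii) cannot be reached in quasi-polynomial time either, unless NP has quasi-polynomial time algorithms.

The exponent $1/13$ is determined by the size of the digraph in Theorem~\ref{thm:fvs}. Since Theorem~\ref{thm:transfer} applies to every digraph, it has consequences for larger exponents as well.

\begin{corollary}\label{cor:barrier}
Suppose that (C), (BC) or (L) has a polynomial time $O((\log n)^\gamma)$-approximation for key Horn functions, where $0<\gamma<1$, and let $\delta>\gamma/(1-\gamma)$. Then, for digraphs on $s$ vertices with $s$ large, the cases $\tau(D)\leq(\log s)^{-\delta}$ and $\tau(D)\geq1/8$ can be distinguished in quasi-polynomial time.
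\end{corollary}
\begin{proof}
Use $\cB(D,t)$ with $t=\lfloor(\log s)^\delta\rfloor$. As above, the optima in the two cases differ by a factor of at least $(t-1)/288$. Here $\log n=O((\log s)^{1+\delta})$, and $\gamma(1+\delta)<\delta$ gives $(\log n)^\gamma=o(t)$.\qed
\end{proof}

For $\gamma<1/2$ one can take $\delta<1$. The $O(\log s\log\log s)$-approximation for feedback vertex sets of Seymour \cite{Seymour95} and Even et al.~\cite{ENSS98} is guaranteed to distinguish the two cases only when $\delta>1$. An exponent below $1/2$ for key Horn minimization would thus improve on that guarantee for such digraphs, in quasi-polynomial time.

\section{Conclusions}

We have shown that clause, body-clause and literal minimization of key Horn functions admit no constant factor approximation unless $\mathrm P=\mathrm{NP}$. Unless NP has quasi-polynomial time algorithms, their approximation ratio is at least a fixed power of $\log k$, so the algorithms of B\'erczi et al.\ are optimal up to the exponent of the logarithm.

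We have not determined this exponent. Theorem~\ref{thm:main} and \cite{BBCKM} place it between $1/13$ and $1$. By Corollary~\ref{cor:barrier}, a smaller construction in Theorem~\ref{thm:fvs} would raise the lower bound with no change to Section~\ref{sec:tree}. Our instances also have bodies of unbounded size, and it remains open how the best ratio grows with $k$ when $k$ is a constant and the running time may depend on it arbitrarily.

\end{document}
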